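\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Alt}{Alt}

\title[The Lusztig--Vogan bijection in all types]
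{A Closed Formula and a Finite Reduction for the Lusztig--Vogan Bijection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Throughout, $G$ is a connected complex reductive group with Lie algebra
$\g$, maximal torus $T$, Weyl group $W$ and weight lattice $\Lambda$.
We choose positive roots $\Phi^+$, with half sum $\rho$ and dominant
weights $\Lambda_+$, and put $N=|\Phi^+|$ and $r=\dim T$. Lengths are
measured with a rational $W$-invariant inner product, which also
identifies weights with rational cocharacters.

An element $e$ of the nilpotent cone $\cN\subset\g$ lies in an
$\mathfrak{sl}_2$-triple $(e,h,f)$. Write $\g_i$ for the
$i$-eigenspace of $h$ and $F$ for the centralizer of the triple in $G$.
The reductive group $F$ has the same irreducible representations as the
centralizer $G^e$. Let $\cO_e$ be the orbit of $e$, and set
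$d_e=N-\frac12\dim\cO_e$. As in \cite{AS}, $\cN_{o,r}$ denotes the set
of conjugacy classes of pairs $(e,\tau)$ with $\tau$ an irreducible
representation of $F$.

The Grothendieck group $K_G(\cN)$ of equivariant coherent sheaves has a
basis $\{A_\lambda\}_{\lambda\in\Lambda_+}$, where $A_\lambda$ has
global sections $\Ind_T^G\lambda$. Given $(e,\tau)$, expand in this
basis a class that comes from $\overline{\cO}_e$ and has fibre $\tau$
at $e$, and record its longest weight. Then $\gamma(e,\tau)$ is the
weight recorded when the class is chosen to make this length as small
as possible. Lusztig \cite{Lu4} and Vogan predicted a bijection
$\cN_{o,r}\to\Lambda_+$, and Bezrukavnikov \cite{Be1} proved that
$\gamma$ is one. He also showed that $\cO_e$ is the orbit attached to
the two-sided cell of the affine Weyl group that contains the shortest
element in the double coset of $\gamma(e,\tau)$ \cite{Be3}.

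These theorems do not say what $\gamma$ is. For $GL(n)$ there are
combinatorial algorithms \cite{Ac,Ru,KP}, and Achar and Sommers
\cite{AS} wrote down the answer for local systems. Wong \cite{Wo}
treated local systems on certain orbits of the other classical groups,
and Chmutova and Ostrik \cite{CO} computed tables for the trivial local
system. The general methods that we know from the literature are
recursive \cite{Os,AV}.

In this paper, we compute $\gamma$ for every pair $(e,\tau)$ and every
$G$, the exceptional groups included. For $\mu\in\Lambda$, let $V(\mu)$
be the virtual $G$-module given by Weyl's character formula. Its
$k$-eigenspace under $h$ is a virtual $F$-module $V(\mu)_k$. Write
$\la S\ra$ for the sum of a set $S$ of roots, and $N_\lambda$ for the
number of positive roots orthogonal to $\lambda$.

\begin{thm}\label{thm:formula}
For $\lambda\in\Lambda_+$ and $e\in\cN$, the virtual $F$-module
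\[
\ell(\lambda,e)=\sum_{S\subset\Phi^+}(-1)^{|S|}\,
V\bigl(\lambda-\la S\ra\bigr)_{N+N_\lambda+d_e-2|S|}
\]
equals $\pm\tau$ if $\lambda=\gamma(e,\tau)$. It is zero if $\lambda$
is not of the form $\gamma(e,\tau)$ for any $\tau$.
\end{thm}

Our second result, Theorem~\ref{thm:levi}, shows that this sum is
needed for only finitely many weights. Let $\cZ$ be the convex hull of
$W\rho$. Given $\lambda\in\Lambda_+$, let $\xi$ be the vector from the
nearest point of $\cZ$ to $\lambda$. Let $M$ be the centralizer of
$\xi$, and $\fu$ the sum of the positive eigenspaces of $\xi$ on $\g$.
If $\lambda=\gamma_M(e,\sigma)$, then
\[
\lambda=\gamma_G(e,\tau),
\]
where $\tau$ is an irreducible representation whose top
$\xi$-eigenspace is $\sigma\otimes(\det\fu^e)^{-1}$. In the other
direction, $\xi$ is read off from the highest weight of $\tau$ by
projecting onto an explicit polytope. For semisimple $G$, the Levi
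subgroup $M$ is proper unless $\lambda\in\cZ$. Inside $\cZ$ we still
rely on an alternating sum, and we do not tabulate its values for
groups of type $F$ or $E$.

The proofs are uniform, and they use neither perverse coherent sheaves
nor the existence of the bijection. They reprove that existence along
the way, together with Bezrukavnikov's theorem \cite{Be2} on the
supports of Ostrik's canonical basis \cite{Os}. Several ideas come from
elsewhere. Detecting cells by leading coefficients on tempered
representations is due to Lusztig \cite{Lu4}. Guilhot and Parkinson
\cite{GP} used the leading term of the Plancherel formula in the same
spirit. Proposition~\ref{prop:planch} is a form of the spherical
Plancherel formula of Heckman and Opdam \cite{HO}, which we derive by
local cohomology in the manner of Teleman \cite{Te}. Moving weights
into a zonotope with Koszul complexes is the technique of \v Spenko and
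Van den Bergh \cite{SV}. The shape of Theorem~\ref{thm:levi} is modelled
on the reduction of Salamanca-Riba and Vogan for $K$-types \cite{SRV}.

The paper is arranged as follows. Section 2 proves
Theorem~\ref{thm:formula}, and Section 3 proves the reduction to Levi
subgroups. In Section 4 we draw consequences for cells and for local
systems, and work out examples in $G_2$ and $E_8$.

\section{Computing $\gamma$ from Hall--Littlewood polynomials}

We write $\Rep(H)$ for the representation ring of a reductive group
$H$. For $a\in\Rep(H)$, let $a^*$ be the dual and $[a]_H$ the
multiplicity of the trivial representation. Both operations are
extended linearly over an indeterminate $v$, and $t=v^2$. For
$\mu\in\Lambda$ put
\[
R_\mu=\sum_{w\in W}w\Bigl(x^\mu\prod_{\alpha\in\Phi^+}
\frac{1-tx^{-\alpha}}{1-x^{-\alpha}}\Bigr)
=\sum_{S\subset\Phi^+}(-t)^{|S|}V(\mu-\la S\ra)\in\Rep(G)[t].
\]
We need two standard facts \cite[\S10]{Ma}. Let $\lambda,\mu$ be
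dominant, and let $W_\lambda(t)$ be the Poincar\'e polynomial of the
stabilizer of $\lambda$; it is monic of degree $N_\lambda$. First, all
weights of $R_\lambda$ lie in $\conv(W\lambda)$, and $x^\lambda$ has
coefficient $W_\lambda(t)$. Second,
\begin{equation}\label{eq:orth}
\Bigl[R_\lambda^*\,R_\mu\sum_{k\ge0}t^k\Sym^k\g\Bigr]_G
=\delta_{\lambda\mu}\,W_\lambda(t)\,(1-t)^{-r}.
\end{equation}
Note also that $R_\lambda^*=R_{-w_0\lambda}$.

For $p\in\Rep(G)[v^{\pm1}]$, define $p^e\in\Rep(F)[v^{\pm1}]$ by
replacing each $G$-module $V$ with $\sum_k v^kV_k$. Since $V_k\cong
V_{-k}$ as $F$-modules, the map $p\mapsto p^e$ commutes with the
involution $p\mapsto\bar p$ that inverts $v$. It also commutes with
$*$. The sum $\ell(\lambda,e)$ is the coefficient of
$v^{N+N_\lambda+d_e}$ in $R_\lambda^e$, so Theorem~\ref{thm:formula} is
contained in the next statement.

\begin{thm}\label{thm:lead}
Let $\lambda\in\Lambda_+$. For every $e$, the degree of $R_\lambda^e$
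in $v$ is at most $N+N_\lambda+d_e$. Equality holds on exactly one
orbit $\cO_\lambda$, and there the leading coefficient is
$\pm\tau_\lambda$ with $\tau_\lambda$ irreducible. The map
$\lambda\mapsto(\cO_\lambda,\tau_\lambda)$ is a bijection
$\Lambda_+\to\cN_{o,r}$, and its inverse is $\gamma$.
\end{thm}

\begin{exam}\label{ex:sub}
In type $G_2$, let $\omega_1$ be the highest weight of the
$7$-dimensional module, and name modules by their dimensions. Then
\begin{align*}
R_{\omega_1}&=(1+t)(\mathbf{7}-t^3),\\
R_{\omega_2}&=(1+t)(\mathbf{14}-t^2\,\mathbf{7}-t),\\
R_{2\omega_1}&=(1+t)(\mathbf{27}-t\,\mathbf{14}-t\,\mathbf{7}).
\end{align*}
For subregular $e$ we have $F=S_3$, and the critical degree is
$6+1+1=8$. The largest eigenvalues of $h$ on $\mathbf 7$,
$\mathbf{14}$, $\mathbf{27}$ are $2$, $4$, $4$. The eigenspace
$\mathbf 7_2$ is the reflection representation, and $\mathbf{14}_4$ is
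the sign. So the trivial, reflection and sign representations are sent
by $\gamma$ to $\omega_1$, $\omega_2$ and $2\omega_1$.
\end{exam}

The proof needs some geometry. Let $\hG=G\times\C^*$, where $z\in\C^*$
acts on $\g$ by $z^{-2}$. We regard $v$ as the identity character of
$\C^*$, so that linear functions on $\g$ have degree $t$. Let $B^-$ be
the Borel subgroup with negative roots and $\mathfrak n^-$ its
nilradical. For $\mu\in\Lambda$, let $A_\mu$ be the class of the derived
direct image on $\cN$ of the line bundle with fibre $\mu$ on
$\widetilde\cN=G\times_{B^-}\mathfrak n^-$. The $A_\lambda$ with
$\lambda\in\Lambda_+$ form a $\Z[v^{\pm1}]$-basis of $K_{\hG}(\cN)$,
and a $\Z$-basis of $K_G(\cN)$ \cite{Os,Be1}. (The reductive case
follows from the simply connected one by decomposing under the centre.)

By the Koszul resolution of $\widetilde\cN$ in $G/B^-\times\g$, the
direct image of $A_\mu$ in $K_{\hG}(\g)=\Rep(G)[v^{\pm1}]$ is
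$(1-t)^rR_\mu$. The $R_\lambda$ are linearly independent. We therefore
identify $K_{\hG}(\cN)$ with their span, in such a way that
$A_\mu=R_\mu$ and a class $p$ has direct image $(1-t)^rp$ on $\g$.

The stabilizer of $e$ in $\hG$ is the semidirect product of
$F\times\C^*$ with the unipotent radical $U^e$ of $G^e$. Here $\C^*$ is
embedded by $z\mapsto(z^h,z)$. The conormal space to $\cO_e$ in $\g$ at
$e$ is
\[
E_e=\sum_{i\ge0}v^{i+2}\,(\g^e\cap\g_i).
\]
It has dimension $r+2d_e$, and its degrees add up to
$\dim\g+\dim\g^e=2(N+d_e+r)$. Its determinant is trivial on $F$,
because $F$ preserves a symplectic form on the tangent space to
$\cO_e$. Writing $\Alt(E)=\sum_k(-1)^k\bigwedge^kE$, we get
\begin{equation}\label{eq:alt}
\Alt(E_e)=1+\dots+(-1)^rv^{2(N+d_e+r)}.
\end{equation}
In particular $\Alt(E_e)$ is not a zero divisor.

\begin{lem}\label{lem:fibre}
Suppose that $p$ comes from a class in $K_{\hG}(Y)$, where
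$Y\subset\cN$ is a closed union of orbits. If $e\notin Y$, then
$p^e=0$. If $\cO_e$ is open in $Y$ and the class has fibre $\sigma$ at
$e$, then $(1-t)^rp^e=\sigma\Alt(E_e)$. If moreover $\sigma=0$, then
$p$ comes from $Y\setminus\cO_e$.
\end{lem}

\begin{proof}
The derived fibre at $e$ of the direct image on $\g$ is $(1-t)^rp^e$.
It vanishes off $Y$. When $\cO_e$ is open in $Y$, it is computed by the
self-intersection formula for the smooth subvariety $\cO_e$. The last
claim is the localization sequence.
\end{proof}

\begin{prop}\label{prop:planch}
There are series $\omega_e\in1+v^{-1}\Rep(F)[[v^{-1}]]$ such that, for
all $\lambda,\mu\in\Lambda_+$,
\[
\sum_e v^{-2(N+d_e)}\bigl[(R_\lambda^e)^*R_\mu^e\,\omega_e\bigr]_F
=\delta_{\lambda\mu}\,W_\lambda(t)\,(1-t^{-1})^{-r}.
\]
The sum is over representatives of the nilpotent orbits.
\end{prop}

\begin{proof}
Let $\cF$ be a bounded complex of $\hG$-equivariant coherent sheaves on
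$\g$ with support in $\cN$, and let $q\in\Rep(G)[v^{\pm1}]$ be its
class. The space $H^\bullet(\g,\cF)^G$ is finite-dimensional, since it
is a finite $\C[\g]^G$-module supported at one point. Its graded Euler
characteristic $\chi$ is thus a Laurent polynomial, equal to
$[q\sum_kt^k\Sym^k\g]_G$.

We compute $\chi$ again from the local cohomology of $\cF$ along the
orbits, taken in an order that refines the closure order. The orbit
$\cO_e$ is smooth of codimension $c=r+2d_e$, with normal space $E_e^\vee$
(the dual of $E_e$, with degrees negated). The local cohomology of the
structure sheaf along it lies in degree $c$. It is filtered with
quotients the bundles $\det E_e^\vee\otimes\Sym^kE_e^\vee$, $k\ge0$.
Next, the $G$-invariant cohomology of an equivariant bundle on $\cO_e$
with fibre $D$ is $H^\bullet(\operatorname{Lie}U^e,D)^F$. Its Euler
characteristic is $[D\Alt((\operatorname{Lie}U^e)^\vee)]_F$. All
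degrees in $E_e^\vee$ and $(\operatorname{Lie}U^e)^\vee$ are negative.
So only finitely many $k$ contribute to each degree, and the series
\[
\omega_e=\Alt\bigl((\operatorname{Lie}U^e)^\vee\bigr)
\sum_{k\ge0}\Sym^kE_e^\vee
\]
has the stated form. Adding the contributions of the orbits gives
\[
\chi=(-1)^r\sum_e v^{-2(N+d_e+r)}\,[q^e\omega_e]_F
\quad\text{in }\Z((v^{-1})).
\]
Now let $\cF$ be the derived tensor product over $\g$ of the complexes
that define $A_{-w_0\lambda}$ and $A_\mu$. Then
$q=(1-t)^{2r}R_\lambda^*R_\mu$, and \eqref{eq:orth} gives
$\chi=\delta_{\lambda\mu}W_\lambda(t)(1-t)^r$. The result follows.
\end{proof}

The last ingredient is Ostrik's canonical basis, whose construction we
recall. Put $H_\lambda=v^{-N_\lambda}R_\lambda$, and let $<$ be the
dominance order.

\begin{lem}\label{lem:can}
Each $R_\mu$ is a $\Z[t]$-combination of the $R_\lambda$ with
$\lambda\in\Lambda_+\cap\conv(W\mu)$. For each $\lambda\in\Lambda_+$
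there is an element
\[
C_\lambda\in H_\lambda+\sum_{\mu<\lambda}v^{-1}\Z[v^{-1}]H_\mu
\quad\text{with}\quad\overline{C_\lambda}=C_\lambda.
\]
\end{lem}

\begin{proof}
Let $\alpha$ be a simple root with reflection $s$. Since
$(1-tx^\alpha)(1-tx^{-\alpha})$ is fixed by $s$, we have
$R_\mu-tR_{\mu+\alpha}=tR_{s\mu}-R_{s\mu-\alpha}$. So if
$\la\mu,\alpha\ra<0$, then $R_\mu$ equals $tR_{s\mu}$ plus terms
indexed by weights strictly between $\mu$ and $s\mu$. Induction gives
the first claim. It also gives
$R_{w_0\lambda}\equiv t^{N-N_\lambda}R_\lambda$ modulo lower terms.
From the definition, $\overline{R_\lambda}=t^{-N}R_{w_0\lambda}$. Hence
$\overline{H_\lambda}\equiv H_\lambda$ modulo lower terms, and the usual
Kazhdan--Lusztig argument produces $C_\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lead}]
\emph{Step 1.} Put $a_{\lambda,e}=v^{-N-d_e}H_\lambda^e$. By
Proposition~\ref{prop:planch},
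\begin{equation}\label{eq:almost}
\sum_e\bigl[a_{\lambda,e}^*\,a_{\mu,e}\,\omega_e\bigr]_F
\in\delta_{\lambda\mu}+v^{-1}\Z[[v^{-1}]].
\end{equation}
Take $\mu=\lambda$, and let $k$ be the largest degree of any
$a_{\lambda,e}$. The coefficient of $v^{2k}$ on the left is a nonzero
sum of squares of multiplicities, and nothing of higher degree occurs.
Hence $k=0$, and the sum of squares is $1$. The constant term of
$a_{\lambda,e}$ is $\ell(\lambda,e)$. It is therefore $\pm\tau_\lambda$
on one orbit $\cO_\lambda$ and zero on all others. Taking
$\mu\ne\lambda$ in \eqref{eq:almost} shows that the pairs
$(\cO_\lambda,\tau_\lambda)$ are distinct.

\medskip
\emph{Step 2.} By Step 1, $C_\lambda^e$ has degree at most $N+d_e$, and
its coefficient in that degree is $\ell(\lambda,e)$. Choose a minimal
closed union of orbits $Y$ from which $C_\lambda$ comes. Let $\cO_e$ be
open in $Y$, and let $\sigma$ be the fibre at $e$. It is nonzero by
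minimality. Let $a\le b$ be the lowest and highest degrees in $\sigma$.
By Lemma~\ref{lem:fibre} and \eqref{eq:alt}, the lowest and highest
degrees in $C_\lambda^e$ are $a$ and $b+2(N+d_e)$, and the leading
coefficient of $C_\lambda^e$ is that of $\sigma$.

Now $C_\lambda^e$ is invariant under $v\mapsto v^{-1}$, so all its
degrees lie between $-(N+d_e)$ and $N+d_e$. This forces
$a=b=-(N+d_e)$. Thus $\sigma=v^{-N-d_e}\ell(\lambda,e)$, and
$\cO_e=\cO_\lambda$. We have shown:
\begin{equation}\label{eq:supp}
C_\lambda\text{ comes from }\overline{\cO}_\lambda,\text{ with fibre }
\pm v^{-N-d_e}\tau_\lambda\text{ at }e\in\cO_\lambda.
\end{equation}

\medskip
\emph{Step 3.} Let $p=\sum c_\mu C_\mu$ come from a closed set $Y$. If
$\cO_e$ is maximal among the $\cO_\mu$ with $c_\mu\ne0$, then
$p^e\ne0$, by \eqref{eq:supp}, Lemma~\ref{lem:fibre} and the
distinctness in Step 1. So $e\in Y$. Applying Lemma~\ref{lem:fibre}
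once more, we obtain:
\begin{equation}\label{eq:expand}
\begin{gathered}
c_\mu\ne0\text{ implies }\cO_\mu\subset Y;\text{ and if }\cO_e
\text{ is open in }Y,\\
\text{the fibre at }e\text{ is }
v^{-N-d_e}\textstyle\sum_{\cO_\mu=\cO_e}\pm c_\mu\tau_\mu.
\end{gathered}
\end{equation}
Every $\tau$ is the fibre of an equivariant coherent sheaf on
$\overline{\cO}_e$. Hence every pair $(e,\tau)$ is some
$(\cO_\lambda,\tau_\lambda)$.

Finally, forget the $\C^*$-action. The images $C_\lambda(1)$ form a
basis of $K_G(\cN)$, unitriangular in the $A_\lambda$. Let
$(e,\tau)=(\cO_\lambda,\tau_\lambda)$. By the localization sequence and
induction on orbits, a class on $\overline{\cO}_e$ with fibre $\tau$ is
$\pm C_\lambda(1)$ plus a combination of the $C_\mu(1)$ attached to
smaller orbits. Dominant weights with $\mu<\nu$ satisfy $|\mu|<|\nu|$.
So this class involves either $A_\lambda$ or some $A_\mu$ with
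$|\mu|>|\lambda|$. The class $\pm C_\lambda(1)$ itself has $\lambda$ as
its unique longest weight. Therefore $\gamma(e,\tau)=\lambda$.
\end{proof}

\section{Reduction to a Levi subgroup}

We begin with notation from convex geometry. Let $Z$ be a polytope in a
Euclidean space. Put $m_Z(\xi)=\max_{z\in Z}\la z,\xi\ra$, and let
$\pi_Z(x)=x-z$, where $z$ is the point of $Z$ nearest to $x$. A point
$z\in Z$ is nearest to $z+\xi$ exactly when $\la z,\xi\ra=m_Z(\xi)$.
The Cauchy--Schwarz inequality gives
\begin{gather}
\la x,\xi\ra\le|\pi_Z(x)|\,|\xi|+m_Z(\xi),\label{eq:cs}\\
\pi_Z(x)=\xi\iff|\pi_Z(x)|\le|\xi|\text{ and }
\la x,\xi\ra=|\xi|^2+m_Z(\xi).\label{eq:cs2}
\end{gather}
The distance $|\pi_Z|$ is a convex function, and $\pi_Z$ preserves
rationality when $Z$ is rational. If $Z$ is stable under a Weyl group
and $x$ is dominant, then $\pi_Z(x)$ is dominant. We write $\pi$ for
$\pi_\cZ$, where
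\[
\cZ=\conv(W\rho)=\sum_{\alpha\in\Phi^+}[-\alpha/2,\alpha/2].
\]

Fix $e$, and choose a maximal torus $T_F$ and a Borel subgroup $B_F$ of
$F^\circ$. Let $\rho_F$ be the half sum of the positive roots. In the
real span of the weights of $T_F$, define
\[
Z_e=\sum_{\beta\text{ in }\g_2}[-\beta/4,\beta/4]
+\sum_{\beta\text{ in }\g_{\ge3}}[-\beta/2,\beta/2],
\]
where $\beta$ runs over the weights of $T_F$, with multiplicity. Let
$\tau$ be an irreducible $F$-module, and $\mu$ the highest weight of
one of its $F^\circ$-constituents. We call the rational cocharacter
\[
\xi=\pi_{Z_e}(\mu+\rho_F)
\]
the \emph{type} of $\tau$. It is dominant for $B_F$, and other choices
replace it by an $F$-conjugate. Let $F_\xi$ be its centralizer in $F$,
and $\tau_\xi$ the eigenspace of $\xi$ in $\tau$ with the largest
eigenvalue.

\begin{lem}\label{lem:top}
The eigenvalue of $\xi$ on $\tau_\xi$ is $\la\mu,\xi\ra$, and
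$\tau_\xi$ is an irreducible $F_\xi$-module. Among the irreducible
$F$-modules of type $\xi$, it determines $\tau$.
\end{lem}

\begin{proof}
Let $H$ be the normalizer of $(B_F,T_F)$ in $F$. Passing to the space
$D$ of highest weight vectors is a bijection from irreducible
$F$-modules to irreducible $H$-modules with dominant weights
\cite[Theorem 1.17]{Vo}. The weights $\mu'$ of $D$ form one $H$-orbit.
By \eqref{eq:cs} and \eqref{eq:cs2}, $\la\mu',\xi\ra\le\la\mu,\xi\ra$,
with equality exactly when $\pi_{Z_e}(\mu'+\rho_F)=\xi$.

Decompose $D=\bigoplus D_{\xi'}$ according to the value $\xi'$ of
$\pi_{Z_e}(\mu'+\rho_F)$. The group $H$ permutes the summands
transitively. So $D_\xi$ is irreducible for $H\cap F_\xi$, and $D$ is
induced from it. But $H\cap F_\xi$ is the analogue of $H$ for $F_\xi$,
and $D_\xi$ is the space of highest weight vectors in $\tau_\xi$. The
lemma follows.
\end{proof}

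\begin{thm}\label{thm:levi}
Let $(e,\tau)\in\cN_{o,r}$ have type $\xi$, and conjugate by $G$ so
that $\xi$ is a dominant rational cocharacter of $T$. Let $M$ be the
centralizer of $\xi$ in $G$, and $\fu$ the sum of the positive
eigenspaces of $\xi$ on $\g$. Then
\[
\gamma_G(e,\tau)=\gamma_M\bigl(e,\ \tau_\xi\otimes\det\fu^e\bigr)
\qquad\text{and}\qquad\pi\bigl(\gamma_G(e,\tau)\bigr)=\xi.
\]
\end{thm}

The triple $(e,h,f)$ lies in $\fm=\operatorname{Lie}M$, and its
centralizer in $M$ is $F_\xi$, so the statement makes sense. Since
$\gamma_G$ is a bijection, the theorem also gives the rule for
$\gamma_G^{-1}$ described in the introduction. For the zero orbit it is
the familiar formula $\gamma(0,V(\mu))=\mu+2\rho$.

We shall deduce the theorem from a lower bound and an upper bound. Both
use the following identities. For an $F$-module $V$ and a rational
cocharacter $\eta$ of $T_F$, let $|V|_\eta$ be half the sum of the
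absolute values of the eigenvalues of $\eta$ on $V$. When $V$ is
self-dual, this is the sum of the positive eigenvalues. By
$\mathfrak{sl}_2$-theory, each $\g_i\cong\g_{-i}$ is self-dual. Also
$\g^e\cong\g_0\oplus\g_1$ and $\g_0\cong\ff\oplus\g_2$, where
$\ff=\operatorname{Lie}F$. Since
$m_{Z_e}(\eta)=\frac12|\g_2|_\eta+|\g_{\ge3}|_\eta$, we find
\begin{equation}\label{eq:ident}
m_{Z_e}(\eta)-\tfrac12|\ff|_\eta
=|\g_{\ge2}|_\eta-\tfrac12|\g_0|_\eta
=\tfrac12|\g|_\eta-|\g^e|_\eta.
\end{equation}

\begin{lem}\label{lem:lower}
Let $M\supset T$ be a Levi subgroup whose Lie algebra contains
$(e,h,f)$. If an irreducible $(F\cap M)$-module $\sigma$ occurs in the
virtual module $\tau\otimes\Alt(\g^e/\fm^e)$, then $\gamma_M(e,\sigma)$
lies in $\conv(W\gamma_G(e,\tau))$.
\end{lem}

\begin{proof}
Put $\lambda=\gamma_G(e,\tau)$. Derived restriction from $\g$ to $\fm$
acts on polynomials by restriction of characters. It takes $C_\lambda$
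to a class $\sum c_\mu C^M_\mu$ that comes from
$Y=\overline{\cO}_e\cap\fm$. If $\mu$ is maximal for the dominance
order of $M$ among the weights with $c_\mu\ne0$, then $x^\mu$ occurs in
$C_\lambda$. Hence all $\mu$ with $c_\mu\ne0$ lie in $\conv(W\lambda)$.

The orbit $M\cdot e$ is open in $Y$, because
$[\g,e]\cap\fm=[\fm,e]$. Apply Lemma~\ref{lem:fibre} to $G$ and to $M$,
and cancel the factor $\Alt(E_e)$ belonging to $M$. The fibre at $e$ of
the restricted class is then, up to sign and at $v=1$, equal to
$\tau\otimes\Alt(\g^e/\fm^e)$. By \eqref{eq:expand} for $M$, we have
$c_\mu\ne0$ for $\mu=\gamma_M(e,\sigma)$.
\end{proof}

\begin{lem}\label{lem:upper}
If $\tau$ has type $\xi$, then $|\pi(\gamma(e,\tau))|\le|\xi|$.
\end{lem}

\begin{proof}
Conjugate so that $h$ is an antidominant cocharacter of $T$. Let $L$ be
its centralizer, with positive roots $\Phi_L^+$, half sum $\rho_L$,
Borel subgroups $B_L^\pm$ and virtual Weyl modules $V_L(\nu)$. Then
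$F=L^e$, and $\Omega=L\cdot e$ is open in $\g_2$. Let $\Psi_i$ be the
set of roots of $\g_i$. Write $\cZ=\cZ'+\cZ''$, where $\cZ'$ is the sum
of the segments $[-\beta/2,\beta/2]$ over $\Phi_L^+\cup\Psi_1$, and
$\cZ''$ is their sum over the $\Psi_i$ with $i\ge2$. Put
\[
x(\nu)=\nu+\rho_L-\tfrac12\la\Psi_1\ra,\qquad
\delta(\nu)=|\pi_{\cZ''}(x(\nu))|.
\]
Both $\la\Psi_1\ra$ and $\cZ''$ are invariant under the Weyl group of
$L$. So $\delta(\nu)=\delta(\nu')$ whenever
$V_L(\nu)=\pm V_L(\nu')\ne0$.

Since $F$ is a reductive subgroup of $L$, the module $\tau$ occurs in
$V_L(\nu)$ for some $L$-dominant $\nu$. Choose such a $\nu$ with
$\delta(\nu)$ minimal. We show that
$|\pi(\gamma(e,\tau))|\le\delta(\nu)\le|\xi|$.

\medskip
\emph{Step 1.} Push the line bundle with fibre $\nu$ on
$G\times_{B^-}\g_{\ge2}$ forward to $\overline{\cO}_e$. The map factors
through the Jacobson--Morozov resolution, so the resulting class has
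fibre $V_L(\nu)$ at $e$, up to a power of $v$. By \eqref{eq:expand},
$C_{\gamma(e,\tau)}$ occurs in it.

As in \cite{Mc}, the Koszul resolution of $G\times_{B^-}\g_{\ge2}$ in
$\widetilde\cN$ writes this class as a combination of the $R_\mu$ with
\[
\mu=\nu+\la S_0\ra-\la S_1\ra,\qquad S_0\subset\Phi_L^+,\quad
S_1\subset\Psi_1.
\]
These weights lie in $x(\nu)+\cZ'$, so $|\pi(\mu)|\le\delta(\nu)$. The
function $|\pi|$ is convex and $W$-invariant. By Lemma~\ref{lem:can},
the same bound holds for every $C_\mu$ that occurs. This proves the
first inequality.

\medskip
\emph{Step 2.} Let $\eta=\pi_{\cZ''}(x(\nu))$. It is $L$-dominant, and
we may assume that it is nonzero. Let $\Psi^+$ and $\Psi^-$ be the sets
of roots in $\Psi_2$ on which $\eta$ is positive and negative. We claim
that
\begin{equation}\label{eq:drop}
\delta(\nu\mp\la S\ra)<\delta(\nu)\quad\text{for }\emptyset\ne
S\subset\Psi^\pm.
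\end{equation}
Indeed, write $x(\nu)=z+\eta$ with $z\in\cZ''$. As $z$ maximizes
$\la\,\cdot\,,\eta\ra$ on $\cZ''$, each $\beta\in\Psi^\pm$ has
coefficient $\pm\frac12$ in $z$. So $z'=z\mp\la S\ra$ lies in $\cZ''$
and does not maximize $\la\,\cdot\,,\eta\ra$. Thus $z'$ is not the point
of $\cZ''$ nearest to $z'+\eta$, which proves \eqref{eq:drop}. By the
choice of $\nu$, the module $\tau$ does not occur in any of these
$V_L(\nu\mp\la S\ra)$.

Let $U^+$ and $U^-$ be the sums of the nonnegative and the nonpositive
eigenspaces of $\eta$ on $\g_2$. They are stable under $B_L^+$ and
$B_L^-$, respectively. The element $e$ defines an $F$-invariant section
of the bundle on $L/B_L^\pm$ with fibre $\g_2/U^\pm$. Its zero set is
\[
X^\pm=\{gB_L^\pm\mid g^{-1}e\in U^\pm\}.
\]
The section is transverse to the zero section, since $[\g_0,y]=\g_2$
for $y\in\Omega$. On $L/B_L^-$, the Koszul complex gives the equality
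of virtual $F$-modules
\[
\sum_{S\subset\Psi^+}(-1)^{|S|}V_L(\nu-\la S\ra)
=\sum_i(-1)^iH^i(X^-,\nu).
\]
So $\tau$ occurs in the cohomology of $X^-$. In particular, $U^-$ meets
$\Omega$.

Suppose that $X^+$ is empty. Then the Koszul complex on $L/B_L^+$ is
exact. A line bundle there with fibre $\mu$ has Euler characteristic
$\pm V_L(\mu-2\rho_L)$, with a fixed sign. Twisting the complex by
$\nu+2\rho_L+\la\Psi^-\ra$, we find that
$\sum_{S\subset\Psi^-}(-1)^{|S|}V_L(\nu+\la S\ra)$ vanishes on $F$.
This is impossible, as $\tau$ occurs in exactly one term. Hence $U^+$
also meets $\Omega$.

\medskip
\emph{Step 3.} The set $\Omega$ is the nonvanishing locus of
\[
\Delta(y)=\det\bigl((\ad y)^2:\g_{-2}\to\g_2\bigr),
\]
because $\Delta(e)\ne0$, and $\Delta(y)\ne0$ implies $[\g_0,y]=\g_2$.
The polynomial $\Delta$ transforms under $L$ by a character $\kappa$.
Contracting a point of $U^\pm\cap\Omega$ with the cocharacter $\pm\eta$
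shows that $\pm\la\kappa,\eta\ra\ge0$. So $\la\kappa,\eta\ra=0$.
Consequently, for each $y\in U^-\cap\Omega$, the component $y_0$ of $y$
fixed by $\eta$ lies in $\Omega$.

Let $Q\supset B_L^-$ be the parabolic subgroup of $L$ whose Lie algebra
$\mathfrak q$ is the nonpositive part of $\g_0$ under $\eta$. We have
$[\mathfrak q,y_0]=U^-$, so $Q\cdot y_0$ is the open $Q$-orbit in
$U^-$. The $\eta$-orbit of $y$ has $y_0$ in its closure, so $y$ lies in
$Q\cdot y_0$ as well. Thus $U^-\cap\Omega$ is a single $Q$-orbit.

Replace $e$ by the $L$-conjugate $y_0$, carrying $\tau$ along. Then
$\eta$ is a rational cocharacter of $F$, and $X^-$ is a bundle over
$F/(F\cap Q)$ with fibre $Q/B_L^-$. Choose $T_F$ and $B_F$ so that
$\eta$ is a dominant cocharacter of $T_F$.

\medskip
\emph{Step 4.} The cohomology of $\nu$ along $Q/B_L^-$ is a module in
degree zero, on which $\eta$ acts by the scalar $\la\nu,\eta\ra$. The
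components of $F/(F\cap Q)$ are the $F$-translates of a partial flag
variety of $F^\circ$. Apply the Borel--Weil--Bott theorem to this
variety. It shows that the weight $\mu+\rho_F$ attached to $\tau$ is
conjugate, under the normalizer of $T_F$ in $F$, to a weight
$\mu'+\rho_F$ with $\la\mu',\eta\ra=\la\nu,\eta\ra$.

By the definition of $\eta$, we have
$\la x(\nu),\eta\ra=|\eta|^2+|\g_{\ge2}|_\eta$. Moreover
$\la\rho_L,\eta\ra=\frac12|\g_0|_\eta$, and $\la\Psi_1\ra$ vanishes on
$\eta$ because $\g_1$ is self-dual. Using \eqref{eq:ident}, we get
\[
\la\mu'+\rho_F,\eta\ra
=|\eta|^2+|\g_{\ge2}|_\eta-\tfrac12|\g_0|_\eta+\tfrac12|\ff|_\eta
=|\eta|^2+m_{Z_e}(\eta).
\]
Now \eqref{eq:cs} gives
$|\xi|=|\pi_{Z_e}(\mu'+\rho_F)|\ge|\eta|=\delta(\nu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:levi}]
Put $\lambda=\gamma_G(e,\tau)$ and $\sigma=\tau_\xi\otimes\det\fu^e$.
By Lemma~\ref{lem:top}, $\sigma$ is irreducible, so we may define
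$\lambda'=\gamma_M(e,\sigma)$.

\medskip
\emph{Step 1.} The top $\xi$-eigenspace of
$\tau\otimes\Alt(\g^e/\fm^e)$ is $\pm\sigma$. So
$\lambda'\in\conv(W\lambda)$ by Lemma~\ref{lem:lower}. By convexity and
Lemma~\ref{lem:upper}, $|\pi(\lambda')|\le|\xi|$.

The cocharacter $\xi$ is central in $M$, so it acts on $\sigma$ by the
scalar $\la\lambda',\xi\ra$. By Lemma~\ref{lem:top} and
\eqref{eq:ident},
\[
\la\lambda',\xi\ra
=|\xi|^2+m_{Z_e}(\xi)-\tfrac12|\ff|_\xi+|\g^e|_\xi
=|\xi|^2+\tfrac12|\g|_\xi=|\xi|^2+m_\cZ(\xi).
\]
Hence $\pi(\lambda')=\xi$, by \eqref{eq:cs2}.

\medskip
\emph{Step 2.} It follows that $\lambda'-\xi$ lies on the face of $\cZ$
that maximizes $\la\,\cdot\,,\xi\ra$. This face is $\conv(W_M\rho)$,
where $W_M$ is the Weyl group of $M$. So $\lambda'$ is $\xi+\rho$ minus
a nonnegative combination of simple roots of $M$. It therefore pairs
positively with the other simple roots of $G$. As it is dominant for
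$M$, it is dominant for $G$.

\medskip
\emph{Step 3.} Making the choices above once for each pair $(e,\tau)$,
we obtain a map $\psi:\Lambda_+\to\Lambda_+$ with
$\psi(\lambda)=\lambda'$. This map is injective. Indeed, $\lambda'$
determines $\xi=\pi(\lambda')$, hence $M$, hence $(e,\sigma)$ up to
$M$-conjugacy, and finally $\tau$ by Lemma~\ref{lem:top}.

Since $\psi(\lambda)$ is dominant and lies in $\conv(W\lambda)$, either
$\psi(\lambda)=\lambda$ or $|\psi(\lambda)|<|\lambda|$. Suppose that
$\lambda$ is a shortest weight not fixed by $\psi$. Then
$\psi(\lambda)$ is fixed, which contradicts injectivity. So $\psi$ is
the identity, and the theorem is proved.
\end{proof}

\section{Cells, local systems, and examples}

Let $\cZ_M$ denote the polytope $\cZ$ for a standard Levi subgroup $M$,
and $\rho_\fu$ the half sum of the roots of $\fu$. In
Theorem~\ref{thm:levi}, the weight $\gamma(e,\tau)$ lies in
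$\xi+\rho_\fu+\cZ_M$. Twisting by a character of $M$ commutes with
$\gamma_M$. Modulo such characters, only finitely many weights project
into $\cZ_M$. So the whole bijection for $G$ is determined by finitely
many values of the sum in Theorem~\ref{thm:formula}. For two-sided
cells we obtain a uniform bound.

\begin{cor}
Let $G$ be simple and simply connected, with Coxeter number
$\mathsf h$. Then $\cO_\lambda$ depends only on the numbers
$\min(\la\lambda,\alpha_i^\vee\ra,\mathsf h)$, where $\alpha_i$ runs
over the simple roots.
\end{cor}

\begin{proof}
Every coroot is at most $\mathsf h-1$ on $\cZ$. So if
$\la\lambda,\alpha_i^\vee\ra\ge\mathsf h$, then $\alpha_i$ is not a
root of the centralizer $M$ of $\pi(\lambda)$. Adding the fundamental
weight $\omega_i$ to $\lambda$ then adds it to $\pi(\lambda)$, and
leaves $M$ unchanged. It twists $\gamma_M^{-1}(\lambda)$ by a
character, so it does not change the orbit.
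\end{proof}

Often no alternating sum is needed at all.

\begin{cor}\label{cor:reg}
In Theorem~\ref{thm:levi}, suppose that $e$ is regular in $\fm$. Then
$\gamma(e,\tau)$ is the minimal $M$-dominant weight whose restriction
to the centre of $M$ is $\tau_\xi\otimes\det\fu^e$.
\end{cor}

\begin{proof}
Here $F_\xi$ is the centre of $M$. For a minimal dominant weight
$\lambda$ of $M$, the class $C^M_\lambda$ is a power of $v$ times
$A^M_\lambda$. Its fibre at a regular element is the restriction of
$\lambda$ to the centre.
\end{proof}

The hypothesis holds whenever $e$ is regular in some Levi subalgebra
and no nonzero weight of $T_F$ on $\g$ vanishes on $\xi$.

We return now to the local systems studied in \cite{AS}. For semisimple
$G$ these are the $\tau$ that are trivial on $F^\circ$, so that
$\mu=0$.

\begin{cor}
Let $G$ be semisimple. All local systems on $\cO_e$ have the same type
$\xi=\pi_{Z_e}(\rho_F)$. Their weights all lie in
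$\xi+\rho_\fu+\cZ_M$, for one Levi subgroup $M$ that depends only on
the orbit. \qed
\end{cor}

\begin{exam}
We finish the computation for $G_2$. Write $(a,b)$ for
$a\omega_1+b\omega_2$. The dominant weights in $\cZ$ are $0$, $\rho$
and the three weights of Example~\ref{ex:sub}. The weight $0$ belongs
to the regular orbit.

For the orbits $A_1$ and $\widetilde A_1$ we have $F=SL(2)$, and we
label $\tau$ by its highest weight $n$. The polytope $Z_e$ is $\{0\}$
for $A_1$ and $[-1,1]$ for $\widetilde A_1$. So $\xi\ne0$, except for
the trivial representation on $\widetilde A_1$, which must then
correspond to the remaining weight $\rho$. When $\xi\neq0$, the
character $\det\fu^e$ is $6$ for $A_1$ and $3$ for $\widetilde A_1$.
Corollary~\ref{cor:reg} gives the rest of the bijection:
\[
\begin{array}{l|l|l}
\text{weight }(a,b)&\text{orbit}&\text{highest weight of }\tau\\ \hline
a\le1,\ a+2b\ge3&\widetilde A_1&a+2b-3\\
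b\le1,\ 2a+3b\ge6&A_1&2a+3b-6\\
a\ge2,\ b\ge2&0&(a-2,b-2)
\end{array}
\]
\end{exam}

\begin{exam}
Let $G$ have type $E_8$, with Bourbaki's numbering, and let $\tau$ be
trivial. We use the weighted Dynkin diagrams listed in \cite{CM}.

For the minimal orbit, $F$ has type $E_7$ and $Z_e=\{0\}$. So
$2\xi=2\rho_F$ is the diagram $(2,1,1,0,1,2,2,2)$ of the orbit $E_7$,
and $M$ has the single simple root $\alpha_4$. By
Corollary~\ref{cor:reg}, $\gamma(e,\tau)$ is $\xi+\rho$ or
$\xi+\rho-\alpha_4/2$. Only the second is integral, and it equals
$(2,2,2,0,2,2,2,2)$.

For the orbit $2A_1$, the group $F$ has type $B_6$, and $Z_e$ is the
cube $[-\frac12,\frac12]^6$. So $\xi=(5,4,3,2,1,0)$ in the standard
coordinates, and $2\xi$ is the diagram $(2,1,1,0,0,0,1,2)$ of the orbit
$D_6$. The derived group of $M$ is $SL(4)$, and $e$ has partition
$[2,2]$ in it. The character $\tau_\xi\otimes\det\fu^e$ restricts to a
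local system for $SL(4)$. By \cite[\S2]{AS}, the two local systems on
this orbit have weights $(0,2,0)$ and $(1,1,1)$. The second would give
the nonintegral weight $\xi+\rho$. The first gives
\[
\gamma(e,\tau)=\xi+\rho-\tfrac12(\alpha_4+\alpha_6)=(2,2,2,0,2,0,2,2).
\]
The two answers are the Dynkin weights of the dual orbits $E_8(a_1)$
and $E_8(a_2)$, in agreement with Conjecture 3.1 of \cite{AS}.
\end{exam}

\end{document}
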